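\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{microtype}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}

\title{The density of odd integers not of the form $p+2^a+2^b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N(x)$ count the odd integers up to $x$ that are not the sum of a prime and two powers of two. Erd\H os asked whether $N(x)\gg x$, and he expected that covering congruences could not prove this. Crocker, Pan, and Ding, Sun and Zhao obtained lower bounds, the best being of the shape $x^{1-o(1)}$. Assuming the generalized Riemann hypothesis for Dirichlet $L$-functions, a proof of which has recently been announced, we show that
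\[
N(x)=\big(\delta+o(1)\big)\frac x2,
\]
where $\delta$ is the limiting proportion of residue classes excluded by finite systems of covering congruences. Hence the answer to Erd\H os' question is negative unless such a system exists. In either case, more than $95\%$ of the odd integers have the form $p+2^a+2^b$.
\end{abstract}

\section{Introduction}

The study of sums of a prime and a power of two goes back to de Polignac \cite{Polignac}, who suggested in 1849 that they include all odd numbers greater than $3$. Romanoff \cite{Romanoff} showed that they include a positive proportion of the odd numbers, and van der Corput \cite{Corput} and Erd\H os \cite{Er50} showed that they also miss a positive proportion. Erd\H os found a residue class in which $n-2^a$ always has a divisor in a fixed finite set of primes. This was the first application of covering congruences.

For two powers of two, write $\calP$ for the set of primes, let $\mathbb N=\{1,2,\ldots\}$, and put
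\[
r(n)=\big|\{(a,b)\in\mathbb N^2:n-2^a-2^b\in\calP\}\big|,
\qquad
N(x)=\big|\{n\le x:n\text{ odd},\ r(n)=0\}\big|.
\]
Crocker \cite{Cr} used Fermat numbers to prove that $N(x)$ is unbounded. Erd\H os (see \cite{Er77,EG}) asked on several occasions whether $N(x)>c_0x$ for some $c_0>0$, while expecting that no covering system would give this. Chen, Feng and Templier \cite{CFT} obtained conditional results, and Pan \cite{Pan} proved $N(x)=x^{1-o(1)}$. Recently Ding, Sun and Zhao \cite{DSZ} sharpened Pan's bound to
\[
N(x)\gg_\eta x\exp\left(-(4+\eta)\frac{\log\log\log x}{\log\log x}\log x\right).
\]
Less is known in the other direction. Romanoff's method bounds the second moment of $r(n)$ by a sieve, and so loses a constant factor. Gallagher \cite{Gallagher} showed that the loss disappears as the number of powers of two tends to infinity; see \cite{JT,LL} for recent quantitative work along these lines. With the number of powers fixed, these methods do not determine the density of the exceptions, or show that it exists.

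We call a residue class $n$ modulo an odd integer $W$ \emph{covered} if
\[
\gcd(n-2^a-2^b,W)>1\qquad\text{for all }a,b\in\mathbb N.
\]
Such a class amounts to a double covering system in the sense of Chen, Li, Tang, Wang and Wang \cite{CLTWW}. No example is known. Let $\delta_w$ be the proportion of covered classes modulo $\prod_{2<p\le w}p$. It is nondecreasing in $w$, and we put
\[
\delta=\lim_{w\to\infty}\delta_w.
\]
By GRH we mean the generalized Riemann hypothesis for Dirichlet $L$-functions. A proof was announced by Alp\"oge in November 2026, and Liu \cite{Liu} has given a written account. We do not rely on that work, and keep GRH as a hypothesis. It enters only through Lemma~\ref{lem:variance}.

Our main result says that covered classes account for the whole density of the exceptional set.

\begin{theorem}\label{thm:main}
Assume GRH. Then, as $x\to\infty$,
\[
N(x)=\big(\delta+o(1)\big)\frac x2.
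\]
Moreover, for every $\eta>0$ there is $c_\eta>0$ such that, for all large $x$, at most $(\delta+\eta)x/2$ odd integers $n\le x$ have $r(n)\le c_\eta\log n$.
\end{theorem}

\begin{corollary}\label{cor:main}
Assume GRH. If there is no covered class, then almost all odd integers are of the form $p+2^a+2^b$. If there is one, then $N(x)\gg x$ for large $x$. In both cases $\delta<0.044$, so the representable integers have density greater than $0.95$ among the odd integers.
\end{corollary}

Thus, if Erd\H os was right about covering systems, his question has a negative answer. We do not decide whether a covered class exists. That is the only part of the question left open under GRH, and it concerns only congruences modulo divisors of the numbers $2^d-1$. For one power of two, X.-G. Sun \cite{XSun} proved that every exceptional \emph{progression} comes from a covering system. Links between covering systems and ``almost all'' statements are known when the prime is replaced by a squarefree number \cite{GS,SZ}.

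The difficulty is that there are only about $\log^2x$ shifts $2^a+2^b$. We overcome it with a bilinear estimate, Lemma~\ref{lem:bilinear}, for the equation $mn-m'n'=D$. It gives cancellation for all but polylogarithmically many $D$, provided that $m$ is larger than $m'$ by a power of $\log x$. Cauchy's inequality then turns the single shift $D$ into a progression of shifts $sD$, to which GRH applies. The price is a congruence modulo $s$, which we remove by averaging over $D$. It follows that, after averaging over powers of two, the pieces of a sieve decomposition at nearby but distinct scales are almost orthogonal. Their sum is therefore small, although we obtain no saving for any one piece. A martingale argument finally shows that the singular series is almost surely positive outside the covered classes.

The decomposition follows Harman's sieve \cite{Harman}, and the use of Cauchy's inequality is a form of Linnik's dispersion method \cite{Linnik}. Determinant equations also occur in recent Type II estimates originating with OpenAI; see Lichtman \cite{Lichtman}. For correlations of almost primes with the shift in a short interval, see Evans \cite{Evans}.

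\section{Auxiliary results}

The letter $p$ denotes a prime, and $P^-(n)$ is the least prime factor of $n$. For $w\ge2$, let $\calD_w$ be the set of squarefree positive integers with no prime factor $\le w$. We write $*$ for Dirichlet convolution and $\|\cdot\|$ for the norm of $\ell^2(\mathbb Z)$.

We begin with a uniform version of a lemma of Romanoff, whose result is the case $w=2$, $e=1$.

\begin{lemma}\label{lem:romanoff}
Let $w\ge2$, and let $e$ divide the least common multiple of the positive integers up to $w$. Then, with an absolute implied constant,
\[
\sum_{d\in\calD_w}\frac1{\varphi(d)\ord_d(2^e)}\ll1.
\]
\end{lemma}

\begin{proof}
Put $\ell(d)=\ord_d(2^e)$. We claim that for $t\ge2$,
\begin{equation}\label{eq:smallorder}
\sum_{p>w,\ \ell(p)\le t}\frac1p\le\log\log t+O(1).
\end{equation}
The primes $p\le t^{12}$ contribute at most $\log\log t+O(1)$, and those in $(w,w^2]$ contribute $O(1)$. Any other prime in the sum has $\ord_p(2)\le p^{1/12}\gcd(p-1,e)$. So either $\ord_p(2)\le p^{1/3}$ or $\gcd(p-1,e)>p^{1/4}$.

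Let $v\ge w^2$. The primes of the first kind in $(v,2v]$ divide $\prod_{j\le(2v)^{1/3}}(2^j-1)$, so there are $O(v^{2/3})$ of them. By the Brun--Titchmarsh inequality,
\[
\sum_{v<p\le2v}\log\gcd(p-1,e)\le\sum_{q\le w}\Lambda(q)\pi(2v;q,1)\ll\frac{v\log w}{\log v},
\]
so there are $O(v\log w/\log^2v)$ of the second kind. Dividing by $v$ and summing over $v=2^jw^2$ gives \eqref{eq:smallorder}.

Since $\ell(p)\mid\ell(d)$ for $p\mid d$, the sum of $1/\varphi(d)$ over $d\in\calD_w$ with $\ell(d)\le t$ is $O(\log t)$. The lemma follows on splitting the values of $\ell(d)$ dyadically.
\end{proof}

We next define the singular series. Put
\[
\Lambda_w(n)=\prod_{2<p\le w}\frac p{p-1}\one_{p\nmid n},
\qquad
Z_w(n)=\E_{a,b}\,\Lambda_w(n-2^a-2^b),
\]
where $a$ and $b$ run over a full period. We also regard $Z_w$ as a random variable on $\prod_{p>2}\mathbb Z/p\mathbb Z$ with the uniform measure, so that $\PP(Z_w=0)=\delta_w$. The mean value of $\Lambda_w(n)\Lambda_w(n+h)$ is
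\[
\fS_w(h)=\prod_{\substack{2<p\le w\\p\mid h}}\Big(1+\frac1{p-1}\Big)\prod_{\substack{2<p\le w\\p\nmid h}}\Big(1-\frac1{(p-1)^2}\Big).
\]

The following lemma shows that, almost surely, the singular series can vanish only at a finite stage.

\begin{lemma}\label{lem:local}
As $w\to\infty$, the variables $Z_w$ converge almost surely and in mean square to a variable $Z$ with $\PP(Z=0)=\delta$.
\end{lemma}

\begin{proof}
Let $W=\prod_{2<p\le w}p$ and $e=\ord_W(2)$. Then $e$ satisfies the hypothesis of Lemma~\ref{lem:romanoff}. Condition on a class $n$ modulo $W$ with $Z_w(n)>0$, and choose $a_0,b_0$ with $\gcd(n-2^{a_0}-2^{b_0},W)=1$. For $v\ge w$, let $Z'_v$ be the average of
\[
\prod_{w<p\le v}\frac p{p-1}\one_{p\nmid n-2^a-2^b}
\]
over $a\equiv a_0$ and $b\equiv b_0\pmod e$. Then $Z'_v$ is a martingale with mean $1$, and $Z_v\ge e^{-2}Z'_v$. As $a$ runs through its class, $2^a$ is equidistributed over $\ord_d(2^e)$ residues modulo any odd $d$. Hence
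\[
\E (Z'_v)^2\le\sum_{d\in\calD_w}\frac{\PP\big(d\mid2^a+2^b-2^{a'}-2^{b'}\big)}{\varphi(d)}\le C_1
\]
by Lemma~\ref{lem:romanoff}, where $(a',b')$ is an independent copy of $(a,b)$ and $C_1$ is absolute. So $Z'_v$ converges almost surely and in mean square. By Cauchy's inequality its limit is positive with probability at least $1/C_1$.

The case $w=2$ gives the convergence of $Z_v$. In general we have shown that
\[
\PP(Z>0\mid n\bmod W)\ge1/C_1\qquad\text{whenever }Z_w(n)>0.
\]
By L\'evy's zero--one law, the left side tends almost surely to $\one_{Z>0}$ as $w\to\infty$. Thus $Z>0$ almost surely on the event that every $Z_w$ is positive, which has probability $1-\delta$. Off this event $Z=0$.
\end{proof}

We need the fundamental lemma of the sieve in the following form; see \cite[Theorem 2.5]{HR}.

\begin{lemma}\label{lem:sieve}
Let $z\ge2$, $s\ge1$ and $N\ge z^s$. From $N$ consecutive integers remove $r_p\le\min(2,p-1)$ residue classes modulo each prime $p\le z$. The number of integers remaining is
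\[
N\prod_{p\le z}\Big(1-\frac{r_p}p\Big)\Big(1+O\big(e^{-s}+e^{-\sqrt{\log N}}\big)\Big).
\]
\end{lemma}

For the rest of this section $u\ge100$ is fixed, $X$ is large, and
\[
L=\log X,\qquad z=X^{1/u}.
\]
Implied constants may depend on $u$ and on the fixed exponents $A,B$ below. We often use the fact that a nonzero integer of size at most $X^2$ has $O(1)$ prime factors exceeding $z$.

Let $\omega$ be Buchstab's function, given by $\omega(t)=1/t$ on $[1,2]$ and $(t\omega(t))'=\omega(t-1)$ for $t>2$. It is Lipschitz on $[1,\infty)$, takes values in $[1/2,1]$, and is at most $3/5$ for $t\ge2$.

\begin{lemma}\label{lem:rough}
Let $z\le y\le v\le X^2$, and let $\chi$ be a character of modulus at most $L^A$. Then
\[
\sum_{n\le v,\ P^-(n)>y}\chi(n)=\one_{\chi\text{ principal}}\int_y^v\omega\Big(\frac{\log t}{\log y}\Big)\frac{dt}{\log y}+O(vL^{-A}).
\]
\end{lemma}

\begin{proof}
Up to $O(v/y)$, the sum equals
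\[
\sum_{1\le j\le2u}\frac1{j!}\sum_{\substack{p_1\cdots p_j\le v\\p_1,\ldots,p_j>y}}\chi(p_1\cdots p_j).
\]
By the Siegel--Walfisz theorem we may replace each sum over a prime in turn by an integral against $\one_{\chi\text{ principal}}\,dt/\log t$. It remains to use the classical identity $\omega=\sum_{j\ge1}\omega_j/j!$, where $\omega_j$ is the $j$-fold additive convolution of $t^{-1}\one_{t>1}$.
\end{proof}

A \emph{prime sequence of length $M$} is the indicator function of the primes in a subinterval of $(M,2M]$. We always assume $z\le M\le X^{6/25}$. A real sequence $\beta$ is \emph{balanced of length $N$} if it is $O(1)$, is supported on integers $n\in(N,2N]$ with $P^-(n)>z$, and satisfies
\begin{equation}\label{eq:balanced}
\sum_{n\le v}\beta(n)\chi(n)\ll NL^{-A}
\end{equation}
for every fixed $A$, all $v$, and all characters $\chi$ of modulus at most $L^A$, including the principal ones.

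The next lemma bounds a variance in very short progressions. Its proof follows Saffari and Vaughan \cite{SV}.

\begin{lemma}\label{lem:variance}
Assume GRH. Let $\alpha$ be a prime sequence of length $M$ and let $\beta$ be balanced of length $N$, where $Y=MN$ lies in $[X,XL^B]$. Let $\psi$ be a character of modulus at most $2L^B$, and put $f=(\alpha\psi)*\beta$. For integers $1\le|q|\le X^{3/4}$ and $1\le J\le2L^B$,
\[
\sum_{k\in\mathbb Z}\Big|\sum_{j=1}^Jf(k+jq)\Big|^2\ll JYL^5.
\]
\end{lemma}

\begin{proof}
We may suppose $q>0$. The function $f$ is $O(1)$ and is supported in $(Y,4Y]$. Only $O(Y/z)$ integers in its support share a factor with $q$, so the terms with $\gcd(k,q)>1$ contribute $O(J^2Y/z)$. Put $h=Jq$ and $S_\chi(y)=\sum_{k\le y}f(k)\chi(k)$. By orthogonality, the other terms contribute
\begin{equation}\label{eq:var1}
\frac1{q\varphi(q)}\sum_{\chi\bmod q}\int|S_\chi(y+h)-S_\chi(y)|^2\,dy.
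\end{equation}
Insert $S_\chi(y+v)$ between the two terms, average over $v\in[2h,3h]$, and change variables. With $t_0=Y/h$, this bounds the integral by a constant times
\[
\max_{0\le\theta\le6/t_0}Y\int_0^\infty|S_\chi(ye^\theta)-S_\chi(y)|^2\frac{dy}y.
\]
By Plancherel's theorem, \eqref{eq:var1} is therefore
\begin{equation}\label{eq:var2}
\ll\frac{J^2L}Y\sum_{\chi\bmod q}\int_{\mathbb R}|\mathcal A(\chi,t)\mathcal B(\chi,t)|^2\min\Big(1,\frac{t_0}{|t|}\Big)^2dt,
\end{equation}
where $\mathcal A(\chi,t)=\sum_m\alpha(m)\psi\chi(m)m^{-it}$ and $\mathcal B(\chi,t)=\sum_n\beta(n)\chi(n)n^{-it}$.

GRH gives the standard estimate (see \cite[Section 5.7]{IK})
\[
\mathcal A(\chi,t)\ll M^{1/2}\log^2\big(X(|t|+2)\big)+\one_{\psi\chi\text{ principal}}\frac M{1+|t|}.
\]
For the first term we use the mean value theorem \cite[Theorem 6.4]{Montgomery},
\[
\sum_{\chi\bmod q}\int_{-t_1}^{t_1}|\mathcal B(\chi,t)|^2\,dt\ll(qt_1+N)N,
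\]
with $t_1=2^it_0$, $i\ge0$. As $qt_0=Y/J\ge N$, this term contributes $O(JYL^5)$ to \eqref{eq:var2}.

The second term occurs for at most one $\chi$. For this character, $\chi(n)=\overline\psi(n)$ on the support of $\beta$ with $O(N/z)$ exceptions. So \eqref{eq:balanced} and partial summation give $\mathcal B(\chi,t)\ll N\min(1,(1+|t|)L^{-A})$ for every $A$. The contribution to \eqref{eq:var2} is $O(J^2YL^{1-A})$, which is acceptable.
\end{proof}

We now come to the main estimate. It requires no structure of the shifts.

\begin{lemma}\label{lem:bilinear}
Assume GRH. Let $\alpha,\alpha'$ be prime sequences of lengths $M,M'$, and let $\beta,\beta'$ be balanced of lengths $X/M,X/M'$. Suppose that $Q=M/M'$ satisfies $L\le Q\le L^B$, and put
\[
C(D)=\sum_{mn-m'n'=D}\alpha(m)\beta(n)\alpha'(m')\beta'(n').
\]
Let $D$ be a random integer with $|D|\le X^{2/3}$ that takes no value with probability greater than $Q^{-10}$. Then
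\[
\E|C(D)|^2\ll X^2L^3Q^{-1/24}.
\]
\end{lemma}

\begin{proof}
Since $C(0)\ll X$, we may condition on $D\ne0$, after which each value has probability $O(Q^{-10})$. Put
\[
N'=X/M',\qquad Y=MN'=QX,\qquad S=Q^{23/24},\qquad K=\lceil Q^{1/12}\rceil.
\]
We first record a counting bound. For $0<|h|\le X$ and $1\le s\le2Q$,
\begin{equation}\label{eq:count}
\sum_{\substack{m_1n_2-m_2n_1=h\\m_1\equiv m_2\ (\mathrm{mod}\ s)}}\alpha(m_1)\alpha(m_2)|\beta'(n_1)\beta'(n_2)|\ll\frac Ys.
\end{equation}
Indeed, there are $O(M^2/s)$ pairs of distinct primes $m_1,m_2$, each giving $O(N'/M)$ solutions. If $m_1=m_2$, then $m_1\mid h$, and such terms contribute $O(N')$.

\medskip
\emph{Step 1: from one shift to a progression.}
The terms of $C(D)$ with $m'\mid n$ have $m'\mid D$ and contribute $O(X/M')$. In the other terms we apply Cauchy's inequality to the $O(X/Q)$ pairs $(m',n)$.

For fixed $(m',n)$, the solutions $(m,n')$ of $mn-m'n'=D$ split into orbits under translation by $(m',n)$. There is a single orbit when $\gcd(m',n)=1$. Fix a Lipschitz function $\Phi$ with $\one_{[1,2]}\le\Phi\le\one_{[1/2,3]}$. Adding the squares of the sums over all the other orbits, we obtain
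\begin{equation}\label{eq:cauchy}
|C(D)|^2\ll\frac XQ\,\calS(D)+\frac{X^2}{z^2},
\end{equation}
where
\[
\calS(D)=\sum_{m',n\in\mathbb Z}\Phi\Big(\frac{m'}{M'}\Big)\sum_{m_1n-m'n_1=D}\ \sum_{s\in\mathbb Z}\alpha(m_1)\beta'(n_1)\alpha(m_1+sm')\beta'(n_1+sn).
\]
Here $m'$ is smaller than the prime $m_1$, so $m'$ and $m_1$ determine $n_1$ modulo $m_1$. Each value of $s$ therefore contributes $O(M'N')=O(X)$, and the range $|s|<S$ contributes $O(YQ^{-1/24})$. The values $s$ and $-s$ contribute equally, and there are no terms with $s>2Q$.

For $S\le s\le2Q$ put $m_2=m_1+sm'$ and $n_2=n_1+sn$. Then
\begin{equation}\label{eq:newshift}
m_1n_2-m_2n_1=sD,\qquad m_1\equiv m_2\pmod s.
\end{equation}
Conversely, \eqref{eq:newshift} implies $n_1\equiv n_2\pmod s$, because $m_1$ is a prime exceeding $s$. So we are summing over all solutions of \eqref{eq:newshift}, with the weight $\Phi((m_2-m_1)/(sM'))$.

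Divide $(M,2M]$ into $K$ equal intervals, and in this weight replace $m_1,m_2$ by the left endpoints $x_1,x_2$ of their intervals. The weight changes by $O(Q/(Ks))$. By \eqref{eq:count}, the total error is $O(YQ/(KS))=O(YQ^{-1/24})$. Up to such errors, $\E\calS(D)$ is thus twice a sum of $K^2$ expressions
\[
U=\E\sum_sc(s)\sum_{\eqref{eq:newshift}}\alpha_1(m_1)\alpha_2(m_2)\beta'(n_1)\beta'(n_2).
\]
Here $\alpha_1,\alpha_2$ are prime sequences of length $M$, and $c(s)=\Phi((x_2-x_1)/(sM'))\one_{S\le s\le2Q}$ is bounded and has bounded variation. By \eqref{eq:cauchy}, it suffices to prove
\begin{equation}\label{eq:Ugoal}
|U|^2\ll Y^2L^6Q^{-5/12}.
\end{equation}

\medskip
\emph{Step 2: expansion in characters.}
Let $\chi,\chi'$ run over primitive characters, including the trivial one, and let $d_\chi$ be the conductor of $\chi$. Put
\[
f_\chi=(\alpha_2\chi)*\beta',\qquad g_{s,\chi}(k)=\E f_\chi(k-sD),\qquad G_\chi=\sum_{s:\ d_\chi\mid s}\frac{c(s)}{\varphi(s)}g_{s,\chi}.
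\]
Since $m_1,m_2$ are coprime to $s$, orthogonality gives
\[
U=\sum_{m,n}\alpha_1(m)\beta'(n)\sum_\chi\chi(m)\overline{G_\chi(mn)}.
\]
Apply Cauchy's inequality to the $O(Y)$ pairs $(m,n)$, and then let $n$ run over all integers. This gives
\begin{equation}\label{eq:U2}
|U|^2\ll Y\sum_{\chi,\chi'}\sum_k\Psi_{\chi\overline{\chi'}}(k)\overline{G_\chi(k)}G_{\chi'}(k),
\qquad
\Psi_\xi(k)=\sum_{m\mid k}\alpha_1(m)\xi(m).
\end{equation}
All the integers $k$ that occur have order of magnitude $Y$, so $\Psi_\xi(k)\ll1$.

\medskip
\emph{Step 3: the terms $\chi=\chi'$.}
Suppose first that $d=d_\chi\le Q^{1/2}$. Insert $s/\varphi(s)=\sum_{l\mid s}\mu^2(l)/\varphi(l)$ in the definition of $G_\chi$. For fixed $l$ and $D$, the shift $sD$ runs over at most $2Q/d$ consecutive multiples of $[d,l]D$. The weight $c(s)/s$ has supremum and variation $O(1/S)$. Partial summation, Lemma~\ref{lem:variance} and the triangle inequality give
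\[
\|G_\chi\|\ll\frac{\log Q}S\Big(\frac{QYL^5}d\Big)^{1/2}.
\]
There are at most $d$ characters of conductor $d$. Hence the sum of $\|G_\chi\|^2$ over $d_\chi\le Q^{1/2}$ is $O(YL^6Q^{3/2}/S^2)$.

For the larger conductors, let $D'$ be an independent copy of $D$. Expand the square, sum over the characters, and use \eqref{eq:count} with $h=s(D-D')$ when $D\ne D'$. We find that
\[
\sum_{\chi:\ d_\chi\mid s}\|g_{s,\chi}\|^2\ll Y+sY\,\PP(D=D')\ll Y.
\]
If $d_\chi>Q^{1/2}$, the sum defining $G_\chi$ has $O(Q^{1/2})$ terms. So Cauchy's inequality gives
\[
\sum_{d_\chi>Q^{1/2}}\|G_\chi\|^2\ll\frac{Q^{1/2}L}{S^2}\sum_{s\le2Q}\ \sum_{\chi:\ d_\chi\mid s}\|g_{s,\chi}\|^2\ll\frac{YLQ^{3/2}}{S^2}.
\]
Since $Q^{3/2}/S^2=Q^{-5/12}$, the terms $\chi=\chi'$ of \eqref{eq:U2} satisfy the bound in \eqref{eq:Ugoal}.

\medskip
\emph{Step 4: the terms $\chi\ne\chi'$.}
Now $\xi=\chi\overline{\chi'}$ is nonprincipal, of modulus at most $4Q^2$. Write $\Psi=\Psi_\xi$ and $I=[Y/2,5Y]$. For $S\le s,s'\le2Q$, a shift of $k$ gives
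\[
\Omega:=\sum_k\Psi(k)\overline{g_{s,\chi}(k)}g_{s',\chi'}(k)
=\sum_{k\in I}\E\,\Psi(k+sD+s'D')\overline{f_\chi(k+s'D')}f_{\chi'}(k+sD).
\]
For fixed $k$, each of the last two factors is bounded and depends on only one of $D,D'$. We remove them by two applications of Cauchy's inequality, and then apply H\"older's inequality in $k$. The result is
\begin{equation}\label{eq:box}
|\Omega|^4\ll Y^3\,\E\sum_{k\in I}\Psi(k+h_{11})\overline{\Psi(k+h_{12})}\,\overline{\Psi(k+h_{21})}\Psi(k+h_{22}),
\end{equation}
where $h_{ij}=sD_i+s'D'_j$ and $D_1,D_2,D'_1,D'_2$ are independent copies of $D$.

Two of the four shifts coincide with probability $O(Q^{-10})$, and then we bound the sum by $O(Y)$. Otherwise, open each $\Psi$ as a sum over a prime in $(M,2M]$. A prime occurring twice divides a nonzero difference of two shifts. There are $O(1)$ such primes, so these terms contribute $O(Y/M)$. Four distinct primes confine $k$ to one class modulo their product. The sum in \eqref{eq:box} is therefore
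\[
|I|\,\Big|\sum_m\frac{\alpha_1(m)\xi(m)}m\Big|^4+O\Big(\frac YM+M^4\Big)\ll YQ^{-10},
\]
by the Siegel--Walfisz theorem and the bound $M^4\le X^{24/25}$. Hence $\Omega\ll YQ^{-5/2}$.

There are $\varphi(s)$ primitive characters with $d_\chi\mid s$. So the sums $\Omega$ enter the double sum in \eqref{eq:U2} with total weight $O(Q^2)$, and the terms $\chi\ne\chi'$ contribute $O(Y^2Q^{-1/2})$. This proves \eqref{eq:Ugoal}, and with it the lemma.
\end{proof}

\section{Proof of the theorem}

We shall construct a minorant for the primes in $(X,2X]$. We then show that its average over the points $n-2^a-2^b$ is usually at least a constant times $Z_w(n)/\log X$, up to a small error. GRH is assumed throughout.

The parameters are as follows. Let $u\ge100$ be a large constant, and let $X$ be large in terms of $u$. Keep $L=\log X$ and $z=X^{1/u}$, and put
\[
\varepsilon=u^{-1/2},\qquad y_1=X^{6/25},\qquad y_2=X^{1/2-\varepsilon},\qquad H=\Big\lfloor\frac L{2\log2}\Big\rfloor.
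\]
From now on implied constants are absolute unless a dependence is indicated. Terms $o(1)$ tend to zero as $X\to\infty$ with the other parameters fixed. Let
\[
R(k)=\one_{P^-(k)>z},\qquad R_X=R\one_{(X,2X]},\qquad V=\prod_{p\le z}\Big(1-\frac1p\Big)\asymp\frac uL.
\]
Let $I\subseteq[X/2,4X]$ be an interval of length at least $X/2$. Let $q\le X^{1-2\varepsilon}$ have no prime factor $\le z$, and let $h$ be even with $|h|\le X^{2/3}$. Lemma~\ref{lem:sieve} with $s=\sqrt u$ gives, for every $k_0$,
\begin{equation}\label{eq:FL}
\begin{aligned}
\sum_{\substack{k\in I\\k\equiv k_0\ (\mathrm{mod}\ q)}}R(k)&=\frac{V|I|}q\big(1+O(e^{-\sqrt u})\big),\\
\sum_{\substack{k\in I\\k\equiv k_0\ (\mathrm{mod}\ q)}}R(k)R(k+h)&=\frac{2V^2\fS_z(h)|I|}q\big(1+O(e^{-\sqrt u})\big).
\end{aligned}
\end{equation}

Define the averaging operator
\[
Tf(n)=\frac1H\sum_{a=1}^Hf(n-2^a).
\]
Let $h_j=\sum_{i\le j}(2^{a_i}-2^{b_i})$, with the exponents independent and uniform in $\{1,\ldots,H\}$. For real, finitely supported $f,f'$ we have
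\begin{equation}\label{eq:inner}
\langle T^jf,T^jf'\rangle=\E\sum_kf(k)f'(k+h_j).
\end{equation}
The variable $h_j$ is even and symmetric, and $|h_j|\le jX^{1/2}$. An integer has $O_j(1)$ representations as a sum of $j$ powers of two, as one sees by removing the largest summand and using induction. Hence
\begin{equation}\label{eq:atoms}
\max_h\PP(h_j=h)\ll_jL^{-j}.
\end{equation}
For $w\ge0$ put
\[
\tau(w)=\sum_{d\in\calD_2,\ d>w}\frac1{\varphi(d)\ord_d(2)}.
\]
By Lemma~\ref{lem:romanoff}, $\tau(w)$ is finite and tends to $0$ as $w\to\infty$.

\begin{lemma}\label{lem:average}
For fixed $j\ge1$ and $w\ge0$,
\[
\E\,\one_{h_j\ne0}\sum_{\substack{d\in\calD_2,\ d>w\\d\mid h_j}}\frac1{\varphi(d)}\le\tau(w)+o(1).
\]
In particular, $\E\,\one_{h_j\ne0}\,\fS_v(h_j)\ll1$ uniformly in $v$.
\end{lemma}

\begin{proof}
For odd $d$ we have $\PP(d\mid h_j)\le1/\ord_d(2)+1/H$. So the terms with $d\le e^{\sqrt L}$ contribute at most $\tau(w)+O(L^{-1/2})$. For $0<|h|\le X$,
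\[
\sum_{d\mid h}\frac{\mu^2(d)\log d}{\varphi(d)}=\frac{|h|}{\varphi(|h|)}\sum_{p\mid h}\frac{\log p}p\ll(\log L)^2,
\]
so the larger $d$ contribute $o(1)$. The last assertion follows from the case $w=0$.
\end{proof}

Our minorant is built from
\[
\kappa(k)=1-\big|\{p\mid k:y_1<p\le y_2\}\big|,\qquad
\rho(k)=\kappa(k)\one_{P^-(k)>y_1}\one_{X<k\le2X}.
\]
Note that $|\kappa(k)|\le3$ for $k\le4X$. If $\rho(k)>0$, then $\rho(k)=1$ and $P^-(k)>y_2$. Let $\calE$ be the set of integers in $(X,2X]$ that are products of two primes exceeding $y_2$. Then
\begin{equation}\label{eq:minorant}
\one_\calP\ge\rho-\one_\calE,\qquad|\calE|\ll\sum_{y_2<p\le\sqrt{2X}}\frac X{pL}\ll\frac{\varepsilon X}L.
\end{equation}

\begin{lemma}\label{lem:decomposition}
If $u$ is large enough, then $\rho=cR_X+g_0-g_1-g_2$, where $c$ is a real number with $cVL\ge1/5$, where $\sum_k|g_0(k)|\ll_uX/L^2$, and where
\[
g_1(k)=R_X(k)\sum_{z<p\le y_2}a_p\Big(\one_{p\mid k}-\frac1p\Big),\qquad g_2=\sum_i\alpha_i*\beta_i.
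\]
The $a_p$ are real and $O(1)$. The index $i$ takes $O(L^3)$ values, the $\alpha_i$ are prime sequences of lengths $P_i$ with disjoint supports in $(z,y_1]$, and $\beta_i$ is balanced of length $X/P_i$, uniformly in $i$.
\end{lemma}

\begin{proof}
Partition $(z,y_1]$ into $O(L^3)$ intervals $(P_i,P_{i+1}]$ with $P_{i+1}/P_i\le1+L^{-2}$. Let $\alpha_i$ be the indicator of the primes in the $i$-th interval, and put
\[
\gamma_i(n)=\kappa(n)\one_{P^-(n)>P_i}\one_{X/P_i<n\le2X/P_i}.
\]
Sorting $k\in(X,2X]$ by its least prime factor gives
\[
\rho(k)=R(k)\kappa(k)-\sum_{\substack{pn=k,\ z<p\le y_1\\P^-(n)\ge p}}\kappa(n).
\]
We replace the last sum, restricted to $(X,2X]$, by $\sum_i\alpha_i*\gamma_i$. This affects only the pairs $(p,n)$ for which $pn$ is within $2X/L^2$ of $X$ or $2X$, or for which $n$ has a prime factor in the same interval as $p$. There are $O_u(X/L^2)$ such pairs.

For $z\le P\le y_1$ and $X/P\le t\le2X$, put
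\[
\Delta_P(t)=\frac1{\log P}\bigg(\omega\Big(\frac{\log t}{\log P}\Big)-\sum_{y_1<p\le y_2}\frac1p\,\omega\Big(\frac{\log(t/p)}{\log P}\Big)\bigg).
\]
Here $t/p\ge X^{13/50}>P$. By Lemma~\ref{lem:rough}, $\Delta_P$ is the density of $\kappa(n)\one_{P^-(n)>P}$, and $\omega(\log t/\log z)/\log z$ is the density of $R$. Let $b_i(t)$ be the quotient of the first by the second when $P=P_i$. On $[X/P_i,2X/P_i]$ we have $|b_i|\le4$, and $b_i$ has variation $O_u(1/L)$. Lemma~\ref{lem:rough} and partial summation show that
\[
\beta_i(n)=\gamma_i(n)-b_i(n)R(n)\one_{X/P_i<n\le2X/P_i}
\]
is balanced.

Put $a_p=b_i(X/P_i)$ for $P_i<p\le P_{i+1}$, and $a_p=1$ for $y_1<p\le y_2$. Then $\sum_i\alpha_i*(\gamma_i-\beta_i)$ differs from $R_X(k)\sum_{p\mid k,\,p\le y_1}a_p$ by a function with $\ell^1$ norm $O_u(X/L^2)$. This gives the decomposition, with $c=1-\sum_pa_p/p\ll\log u$.

To estimate $c$, sum the decomposition over $k$. By \eqref{eq:FL} and \eqref{eq:balanced},
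\[
\sum_k\rho(k)=cVX+O\big(VXe^{-\sqrt u}\log u\big)+o(X/L).
\]
On the other hand, this sum equals $\int_X^{2X}\Delta_{y_1}(t)\,dt+o(X/L)$. Every argument of $\omega$ in this integral exceeds $2$, so
\[
\Delta_{y_1}(t)\ge\frac{25}{6L}\Big(\frac12-\frac35\log\frac{25}{12}\Big)>\frac{0.24}L.
\]
Hence $cVL\ge1/5$ for large $u$.
\end{proof}

The term $g_1$ is handled by the sieve alone.

\begin{lemma}\label{lem:typeI}
We have $\|T^2g_1\|^2\ll u^3e^{-\sqrt u}X/L^2$.
\end{lemma}

\begin{proof}
Let $h\ne0$ be a value of $h_2$, and expand $\sum_kg_1(k)g_1(k+h)$ as a sum over pairs $p,p'$. The pairs with $p=p'$ contribute
\[
\ll X\sum_{p>z}\Big(\frac{\one_{p\mid h}}p+\frac1{p^2}\Big)\ll_u\frac Xz.
\]
For $p\ne p'$ we apply \eqref{eq:FL} with $q=1,p,p',pp'$. The four main terms cancel. Since $\sum_{z<p\le y_2}1/p\ll\log u$, the errors total $O(XV^2\fS_z(h)e^{-\sqrt u}\log^2u)$. We now average over $h_2$, using \eqref{eq:inner} and Lemma~\ref{lem:average}. By \eqref{eq:atoms}, the value $h_2=0$ contributes only $O_u(X/L^3)$.
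\end{proof}

For $g_2$ we use the orthogonality between scales given by Lemma~\ref{lem:bilinear}.

\begin{lemma}\label{lem:typeII}
For fixed $u$ we have $\|T^2g_2\|^2=o(X/L^2)$.
\end{lemma}

\begin{proof}
Put $\sigma=L^{600}$ and $\lambda=(\log\sigma)/L$. Write $g_2=\sum_rF_r$, where
\[
F_r=\sum_{i:\ \sigma^r\le P_i<\sigma^{r+1}}\alpha_i*\beta_i
\]
and $r$ runs over at most $1/\lambda$ consecutive integers. The function $F_r$ is supported in $(X,3X]$. It satisfies $F_r(k)\ll R(k)\sum_{p\in\calP_r}\one_{p\mid k}$, where $\calP_r$ is a set of primes in $(z,y_1]$ with $\sum_{p\in\calP_r}1/p\ll_u\lambda$. Using \eqref{eq:FL} as an upper bound in the argument of Lemma~\ref{lem:typeI}, we obtain
\begin{equation}\label{eq:block}
\|T^2F_r\|^2\ll_u\frac{\lambda^2X}{L^2}+\frac{\lambda X}{L^3}\ll\frac{\lambda^2X}{L^2}.
\end{equation}
In the same way, since $g_2\ll_uR\one_{(X,3X]}$ and $\PP(h_1=0)\ll1/L$,
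\begin{equation}\label{eq:onestep}
\|Tg_2\|^2\ll_uX/L^2.
\end{equation}

Fix a large integer $K$, and suppose that $2\le|r-r'|\le K$. The lengths of a prime sequence in $F_r$ and one in $F_{r'}$ differ by a factor $Q$ with $\sigma\le Q\le\sigma^{K+1}$. Put $j_0=6000(K+1)+1$. By \eqref{eq:atoms}, Lemma~\ref{lem:bilinear} applies to $D=h_j$ for each fixed $j\ge j_0$. Summing over $O(L^6)$ pairs of sequences, we get
\begin{equation}\label{eq:highpowers}
\langle T^jF_r,T^jF_{r'}\rangle\ll_{u,K,j}L^6\cdot XL^{3/2}\sigma^{-1/48}=XL^{-5}.
\end{equation}

We pass from large $j$ to $j=3$ by polynomial approximation. For a positive integer $J$ and $0\le t\le1$, write
\[
t^3=t^3\big(1-(1-t^{j_0})^J\big)+t^3(1-t^{j_0})^J.
\]
The first term is a linear combination of powers $t^j$ with $j\ge j_0$. The second is at most $\eta_Jt^2$, where $\eta_J=\max_{0\le t\le1}t(1-t^{j_0})^J$ tends to $0$ as $J\to\infty$. Take $t=|H^{-1}\sum_{a\le H}e^{2\pi i2^a\theta}|^2$, the Fourier multiplier of $T^*T$. Then Parseval's identity and \eqref{eq:highpowers} give
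\[
|\langle T^3F_r,T^3F_{r'}\rangle|\le\eta_J\|T^2F_r\|\,\|T^2F_{r'}\|+O_{u,K,J}(XL^{-5}).
\]
Choose $J$ with $\eta_J\le1/K$. By \eqref{eq:block} and the bound $\lambda\ge1/L$, the right side is $O_u(K^{-1}\lambda^2X/L^2)$ for large $X$. When $|r-r'|\le1$, we use \eqref{eq:block} and the fact that $T$ is a contraction. It follows that a sum of at most $K$ consecutive functions $T^3F_r$ has squared norm $O_u(K\lambda^2X/L^2)$.

The function $T^3g_2$ is made up of $O(1/(K\lambda))$ such sums. Hence
\[
\|T^3g_2\|\ll_uK^{-1/2}X^{1/2}/L.
\]
By Parseval's identity and Cauchy's inequality, $\|T^2g_2\|^2\le\|Tg_2\|\,\|T^3g_2\|$. With \eqref{eq:onestep}, this is $O_u(K^{-1/2}X/L^2)$. The lemma follows because $K$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ lies in a covered class modulo $W$ and $n=p+2^a+2^b$, then $p\mid W$. Only $O_W(\log^2x)$ integers $n\le x$ arise in this way. So $N(x)\ge(\delta_w-o(1))x/2$ for every $w$, and hence $N(x)\ge(\delta-o(1))x/2$. It remains to prove the second assertion of the theorem, which contains the matching upper bound.

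Fix $w\ge3$. Let $\mathcal N$ be the set of odd integers in $(X+2^{H+1},2X]$, and write $\E_n$ for the average over $\mathcal N$. On $\mathcal N$ we have $T^2R_X=2V\,T^2\Lambda_z$. We first compare $T^2\Lambda_z$ with $Z_w$. Let $v,v'\in\{w,z\}$, and let $s,s'$ be numbers of the form $2^a+2^b$ with $1\le a,b\le H$. Lemma~\ref{lem:sieve} gives
\[
\E_n\,\Lambda_v(n-s)\Lambda_{v'}(n-s')=\fS_{\min(v,v')}(s-s')\big(1+O(e^{-\sqrt u})\big).
\]
For $h\ne0$,
\[
\fS_z(h)-\fS_w(h)\le\sum_{\substack{d\in\calD_2,\ d>w\\d\mid h}}\frac1{\varphi(d)},
\]
while $\fS_z(0)\PP(h_2=0)\ll1/L$. Expanding the square and using Lemma~\ref{lem:average}, we obtain
\[
\E_n|T^2\Lambda_z(n)-T^2\Lambda_w(n)|^2\le\tau(w)+O(e^{-\sqrt u})+o(1).
\]
Also $T^2\Lambda_w=Z_w+O_w(1/H)$, by periodicity in the exponents.

Now $r(n)\ge H^2\,T^2\one_\calP(n)$. By \eqref{eq:minorant} and Lemma~\ref{lem:decomposition}, for $n\in\mathcal N$,
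\begin{equation}\label{eq:final}
\frac L{H^2}\,r(n)\ge\frac25Z_w(n)-E(n),
\end{equation}
where
\[
E=|T^2\Lambda_z-Z_w|+L\big(T^2\one_\calE+T^2|g_0|+|T^2g_1|+|T^2g_2|\big).
\]
The comparison just made, together with \eqref{eq:minorant} and Lemmas~\ref{lem:decomposition}, \ref{lem:typeI} and \ref{lem:typeII}, shows that
\begin{equation}\label{eq:meanerror}
\E_nE(n)\ll\tau(w)^{1/2}+u^{-1/2}+o(1).
\end{equation}

Let $\eta>0$. By Lemma~\ref{lem:local} there is $t>0$ with $\PP(Z\le2t)<\delta+\eta/4$. Then $\PP(Z_w<t)<\delta+\eta/2$ for all large $w$. Fix $w$ and $u$ so large that this holds and that, by \eqref{eq:meanerror}, we have $E(n)>t/5$ for a proportion at most $\eta/4$ of $\mathcal N$. As $Z_w$ is periodic with odd period, the proportion of $n\in\mathcal N$ with $Z_w(n)<t$ tends to $\PP(Z_w<t)$.

So, for large $X$, all $n\in\mathcal N$ outside a proportion $\delta+3\eta/4$ satisfy $Z_w(n)\ge t$ and $E(n)\le t/5$. For these, \eqref{eq:final} gives
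\[
r(n)\ge\frac{tH^2}{5L}>\frac t{20}\log n.
\]
Summing over $X=x/2,x/4,\ldots$ proves the theorem, with $c_\eta=t/20$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A covered class exists if and only if $\delta_w>0$ for some $w$, that is, if and only if $\delta>0$. So the first two assertions follow from Theorem~\ref{thm:main}.

For $h\ne0$ let $\fS(h)=\lim_{w\to\infty}\fS_w(h)$. Khalfalah and Pintz \cite{KP} proved that
\[
\lim_{H\to\infty}\E\,\one_{h_2\ne0}\,\fS(h_2)=1+A(2),\qquad A(2)<0.0555.
\]
We have $\E Z_w^2=\lim_{H\to\infty}\E\,\fS_w(h_2)$ and $\fS(h)\ge\fS_w(h)\prod_{p>w}(1-(p-1)^{-2})$. Letting $w\to\infty$ gives $\E Z^2<1.0555$.

The variable $Z_3$ equals $3/4$ when $3\mid n$ and $9/8$ otherwise, so $\E Z_3^2=33/32$. It is the conditional expectation of $Z$ given $n$ modulo $3$. Therefore
\[
\delta=\PP(Z=0)\le\frac{16}9\,\E(Z-Z_3)^2=\frac{16}9\Big(\E Z^2-\frac{33}{32}\Big)<0.044.\qedhere
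\]
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{1pt}

\bibitem{CLTWW}
Y. Chen, H. Li, S. Tang, W. Wang and Y. Wang, {\it On integers not representable as $\pm p\pm a^k$ or $\pm p\pm a^k\pm a^\ell$,} arXiv:2612.48630.

\bibitem{CFT}
Y.-G. Chen, R. Feng and N. Templier, {\it Fermat numbers and integers of the form $a^k+a^l+p^\alpha$,} Acta Arith. {\bf135} (2008), 51--61.

\bibitem{Corput}
J. G. van der Corput, {\it On de Polignac's conjecture,} Simon Stevin {\bf27} (1950), 99--105.

\bibitem{Cr}
R. Crocker, {\it On the sum of a prime and of two powers of two,} Pacific J. Math. {\bf36} (1971), 103--107.

\bibitem{DSZ}
Y. Ding, Y.-C. Sun and L. Zhao, {\it An improved lower bound for odd integers not of the form $p+2^a+2^b$,} arXiv:2607.05357.

\bibitem{Er50}
P. Erd\H os, {\it On integers of the form $2^k+p$ and some related problems,} Summa Brasil. Math. {\bf2} (1950), 113--123.

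\bibitem{Er77}
P. Erd\H os, {\it Problems and results on combinatorial number theory. III,} in: Number Theory Day (New York, 1976), Springer, 1977, 43--72.

\bibitem{EG}
P. Erd\H os and R. L. Graham, {\it Old and New Problems and Results in Combinatorial Number Theory,} Monographies de L'Enseignement Math\'ematique, 1980.

\bibitem{Evans}
N. Evans, {\it Correlations of almost primes,} arXiv:2102.12297.

\bibitem{Gallagher}
P. X. Gallagher, {\it Primes and powers of 2,} Invent. Math. {\bf29} (1975), 125--142.

\bibitem{GS}
A. Granville and K. Soundararajan, {\it A binary additive problem of Erd\H os and the order of $2$ mod $p^2$,} Ramanujan J. {\bf2} (1998), 283--298.

\bibitem{HR}
H. Halberstam and H.-E. Richert, {\it Sieve Methods,} Academic Press, London, 1974.

\bibitem{Harman}
G. Harman, {\it Prime-Detecting Sieves,} Princeton University Press, 2007.

\bibitem{IK}
H. Iwaniec and E. Kowalski, {\it Analytic Number Theory,} Amer. Math. Soc. Colloq. Publ. 53, 2004.

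\bibitem{JT}
D. R. Johnston and T. Trudgian, {\it An update on the Linnik--Goldbach problem,} arXiv:2605.17825.

\bibitem{KP}
A. Khalfalah and J. Pintz, {\it On the representation of Goldbach numbers by a bounded number of powers of two,} in: Elementare und analytische Zahlentheorie, Franz Steiner Verlag, Stuttgart, 2006, 129--142.

\bibitem{LL}
H. Li and Z. Liu, {\it $6$ powers of $2$ in the Linnik--Goldbach problem,} arXiv:2610.15784.

\bibitem{Lichtman}
J. D. Lichtman, {\it Improved bounds for the binary Chowla conjecture,} arXiv:2611.28392.

\bibitem{Linnik}
Yu. V. Linnik, {\it The Dispersion Method in Binary Additive Problems,} Amer. Math. Soc., 1963.

\bibitem{Liu}
B. Liu, {\it On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions,} arXiv:2611.38136.

\bibitem{Montgomery}
H. L. Montgomery, {\it Topics in Multiplicative Number Theory,} Lecture Notes in Math. 227, Springer, 1971.

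\bibitem{Pan}
H. Pan, {\it On the integers not of the form $p+2^a+2^b$,} Acta Arith. {\bf148} (2011), 55--61.

\bibitem{Polignac}
A. de Polignac, {\it Six propositions arithmologiques d\'eduites du crible d'Eratosth\`ene,} Nouv. Ann. Math. {\bf8} (1849), 423--429.

\bibitem{Romanoff}
N. P. Romanoff, {\it \"Uber einige S\"atze der additiven Zahlentheorie,} Math. Ann. {\bf109} (1934), 668--678.

\bibitem{SV}
B. Saffari and R. C. Vaughan, {\it On the fractional parts of $x/n$ and related sequences. II,} Ann. Inst. Fourier {\bf27} (1977), no.~2, 1--30.

\bibitem{XSun}
X.-G. Sun, {\it On the density of integers of the form $2^k+p$ in arithmetic progressions,} Acta Math. Sin. (Engl. Ser.) {\bf26} (2010), 155--160.

\bibitem{SZ}
Y.-C. Sun and L. Zhao, {\it The optimal scale in Linnik's microsquare problem for almost all integers,} arXiv:2609.13894.

\end{thebibliography}
\end{document}
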